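\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Rep}{Rep}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\vol}{vol}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\SO}{\mathrm{SO}}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}\newcommand{\CC}{\mathbb C}\newcommand{\FF}{\mathbb F}
\newcommand{\fO}{\mathfrak O}\newcommand{\fp}{\mathfrak p}
\newcommand{\cA}{\mathcal A}\newcommand{\cV}{\mathcal V}\newcommand{\cH}{\mathcal H}
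\newcommand{\cN}{\mathcal N}\newcommand{\cT}{\mathcal T}
\newcommand{\sO}{\mathsf O}\newcommand{\sR}{\mathsf R}
\newcommand{\bF}{\breve F}\newcommand{\bE}{\breve E}

\begin{document}
\title{Congruences between wildly and tamely ramified reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a wildly ramified connected reductive group over a non-archimedean local field $F$ of residue characteristic $p$, and let $j$ be the first positive upper ramification break of its splitting field. Assume that the fixed subgroup of wild inertia in $\hat G$ is connected, as it is when $G$ is simply connected or adjoint. This subgroup is dual to a tamely ramified group $H$. We prove that the stabilizers of points in the buildings of $G$ and $H$ are congruent up to level $(1-1/p)j$, and that the corresponding Hecke algebras are isomorphic. Hence the category of representations of $H(F)$ of depth less than $(1-1/p)j$ is a direct factor of the category of smooth representations of $G(F)$. The pairs $(G,H)$ include $(\mathrm U_{2N},\SO_{2N+1})$, $({}^2E_6,F_4)$ and $({}^3D_4,G_2)$. For general linear and even unitary groups we show that, for large $j$, the transfer is the one predicted by Langlands functoriality.
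\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a non-archimedean local field of residue characteristic $p$, and let $E/F$ be a totally ramified cyclic extension of degree $p$ with ramification break $j$. For $m\le(1-1/p)j$ the norm map is additive modulo $\fp_F^m$, and induces a ring isomorphism
\begin{equation}\label{normiso}
\fO_E/\fp_E^m\cong\fO_F/\fp_F^m.
\end{equation}
The theory of the field of norms rests on this congruence (see \cite{Win}). One may read it as a congruence between the wildly ramified group $\Res_{E/F}\GL_k$ and the split group $\GL_k$. In this article we show that such a congruence exists for essentially every wildly ramified reductive group, usually with a group of a different Cartan type, and that it extends to Hecke algebras and representations.

The question comes from the theory of close local fields, whose main results are as follows. Suppose that $F$ and $F'$ are $l$-close, that is, $\fO_F/\fp_F^l\cong\fO_{F'}/\fp_{F'}^l$.

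\smallskip\noindent(a) By Deligne \cite{Del}, the Weil groups of $F$ and $F'$ become isomorphic modulo their $l$-th upper ramification subgroups $I_F^l$ and $I_{F'}^l$.

\smallskip\noindent(b) By Kazhdan \cite{Kaz}, a split group has the same Hecke algebra of level $m$ over $F$ and over $F'$, if $l$ is large compared with $m$.

\smallskip\noindent(c) Building on the theorem of Chai and Yu for tori \cite{CY}, Ganapathy \cite{Gan19} attached to a connected reductive group $G$ over $F$ a group $G'$ over $F'$ with the same root datum, and proved that their parahoric group schemes are congruent. She then extended (b) to these groups \cite{Gan22,Gan26}.

\smallskip
In (c) the integer $l$ is chosen after $G$, and $I_F^l$ must act trivially on the root datum. This leaves out groups that are more ramified than the fields are close. Along a sequence of $p$-adic fields approaching $\FF_q(\!(t)\!)$, the break of the splitting field of a unitary or triality group can tend to infinity, and then (c) supplies no limit for the representation theory.

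The Galois side suggests the answer. Let $P$ be the wild inertia group of the splitting field of the quasi-split form of $G$, and let $j$ be the largest number such that $I_F^j$ maps onto $P$. A parameter $\varphi$ of $G$ with $\varphi(\gamma)=1\rtimes\gamma$ for all $\gamma\in I_F^j$ necessarily factors through
\[\iota:{}^LH=\hat G^P\rtimes W_F\hookrightarrow\hat G\rtimes W_F={}^LG .\]
We assume that $\hat G^P$ is connected, so that the left side is the $L$-group of a tamely ramified group $H$. For quasi-split $G$ the basic examples are these.
\[
\begin{array}{c|c|c|c|c|c|c|c}
p&\text{any}&2&2&2&2&2&3\\\hline
G&\Res_{E/F}H_E&\mathrm U_{2N}&\mathrm{SU}_{2N}&\mathrm{SU}_{2N+1}&{}^2\mathrm{Spin}_{2N+2}&{}^2E_6&{}^{3,6}D_4\\\hline
H&H\text{ (split)}&\SO_{2N+1}&\mathrm{Spin}_{2N+1}&\mathrm{Sp}_{2N}&\mathrm{Sp}_{2N}&F_4&G_2
\end{array}
\]
One therefore expects $G(F)$ and $H(F)$ to have the same representations in depth small compared with $j$.

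We now describe our results. The field $F$ may have either characteristic, and $G$ need not be quasi-split. Fix a real number $r$ with
\[0<r\le s:=(1-1/p)\,j .\]
We construct a suitable inner form $H$ and identify an apartment of $G(F)$ with one of $H(F)$. For each rational point $x$ of it we construct an open normal subgroup $K_x$ of the stabilizer $G(F)_x$, and an isomorphism
\[G(F)_x/K_x\cong H(F)_x/H(F)_{x,r},\]
where $H(F)_{x,r}$ is the Moy--Prasad subgroup (Theorem \ref{congF}). The constant $1-1/p$ cannot be increased in this construction (Remark \ref{sharp}). Our main result, Theorem \ref{hecke}, is an isomorphism of Hecke algebras over $\ZZ[1/p]$,
\[\cH(G(F),K_x)\cong\cH(H(F),H(F)_{x,r}),\]
which matches double cosets and their volumes. It yields an equivalence of categories
\begin{multline*}
\{\text{smooth complex representations of }H(F)\text{ of depth}<r\}\\
\xrightarrow{\ \cT\ }\{\text{smooth complex representations of }G(F)\text{ generated by vectors fixed by some }K_x\}.
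\end{multline*}
The second category is a product of Bernstein blocks, and contains all representations of depth less than $r/(2|P|)$. The equivalence commutes with parabolic induction and Jacquet functors. It preserves supercuspidal, square-integrable and tempered representations, and for semisimple groups it preserves formal degrees (Theorem \ref{reps}). For small $r$ it identifies the depth-zero categories of $G(F)$ and $H(F)$, whatever the value of $j$.

In Section \ref{params} we compare $\cT$ with $\iota$. For all semisimple $G$, the formal degree conjecture is invariant under the pair $(\cT,\iota)$, for parameters trivial on $I_F^j$. When $j$ is large compared with the rank and the depth of the parameter, $\cT$ is base change for $\GL_k$, and it is the functorial transfer from $\SO_{2N+1}$ to $\mathrm U_{2N}$ for the correspondences of Arthur and Mok. We expect that $\cT$ induces $\iota$ on Fargues--Scholze parameters in general, but we do not prove this.

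Several earlier results point in this direction. Solleveld \cite{Sol} matched the unipotent representations of a ramified group with those of an unramified companion group. Dat \cite{Dat} proposed that $L$-homomorphisms such as $\iota$ should induce equivalences between sums of blocks; for tame groups see \cite{DF}. Stulemeijer \cite{Stu} found that $\SL_2(\FF_{2^n}(\!(t)\!))$ is a Chabauty limit of groups $\mathrm{SU}_3$ acting on a tree. Louren\c co \cite{Lou}, following Tits, showed that twisted loop groups specialize to non-standard pseudo-reductive groups in the wild characteristics. We know of no earlier comparison of the Hecke algebras of $G$ and $H$ in positive depth when their Cartan types differ.

The proof does not go through the classification. The map \eqref{normiso} is additive because it takes values in invariants modulo traces. We apply the same operation to the coordinate ring of the split form of $G$ over $\ZZ$, and obtain the coordinate ring of $H$ over $\FF_p$ (Proposition \ref{brauer}). This is a group-theoretic relative of Jantzen's twining formula \cite{Jan} and of the folding of quantum groups modulo $p$ by Shoji and Zhou \cite{SZ}. Evaluation on a graded ring then gives congruences at all points of an apartment simultaneously. Because they are simultaneous, they extend to Hecke algebras with no loss of level.

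\section{Some background}

\subsection{Notation}
Let $\omega$ be the valuation with $\omega(F^\times)=\ZZ$, and let $\bF$ be the completed maximal unramified extension of $F$. For a finite extension $L_1$ of $F$ or $\bF$, put $U^i_{L_1}=1+\fp_{L_1}^i$ and $(L_1)_{\ge c}=\{u\in L_1:\omega(u)\ge c\}$.

The quasi-split inner form $G^*$ of $G$ is given by a Galois action on a pinned split $\ZZ$-group $(G_0,B_0,T_0,\{x_\alpha\})$. Write $X=X^*(T_0)$ and $Y=X_*(T_0)$. Let $W$ be the Weyl group and $T\subset G^*$ the form of $T_0$. Fix a finite, wildly ramified Galois extension $E/F$ through which the action factors; it need not be minimal. Let $\bE=E\bF$, let $P\neq1$ be the wild inertia subgroup of $\Gal(\bE/\bF)$, and put $L=\bE^P$ and $e=[L:\bF]$. Let $j$ be the largest number with $\Gal(E/F)^j=P$. We fix $0<r\le s=(1-1/p)j$ and put $n=\lceil er\rceil$. We assume throughout that
\begin{equation}\label{C}
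\text{the group of coinvariants $Y_P$ is torsion-free.}
\end{equation}
Equivalently, $\hat G^P$ is connected \cite[Theorem 1.1]{ALRR}. This holds whenever $P$ permutes a basis of $Y$, and so for all simply connected and all adjoint groups.

Buildings are always extended buildings. An element $t$ of a torus acts on the apartment by the translation $-\omega(t)$, where $\chi(\omega(t))=\omega(\chi(t))$ for all characters $\chi$.

\subsection{Norms and traces}
\begin{lemma}\label{ram}
Let $L\subset L_1\subset L_2\subset\bE$.
\begin{enumerate}
\item[(a)] $P$ acts trivially on $\bE^\times/U^n_{\bE}$.
\item[(b)] The norm induces an isomorphism $L_2^\times/U^n_{L_2}\to L_1^\times/U^n_{L_1}$.
\item[(c)] If $[L_2:L]=p$, then $\omega(\Tr_{L_2/L}u)\ge\omega(u)+s$ for all $u\in L_2$.
\item[(d)] If $p=2=[L_2:L_1]$, then every class in $L_2^\times/U^n_{L_2}$ contains an element $v$ with $\Tr_{L_2/L_1}v\in\Nm_{L_2/L_1}(L_2)$.
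\end{enumerate}
\end{lemma}
\begin{proof}
The number $ej$ is the largest $i$ with $P_i=P$ in the lower numbering. So it is an integer, $n\le ej$, and (a) follows. Every subgroup $P'\subset P$ also satisfies $P'_{ej}=P'$. Hence, if $[L_2:L_1]=p$, then $L_2/L_1$ is cyclic with break $t\ge ej$. By \cite[V, \S3]{Ser}, the norm then maps $U^i_{L_2}$ into $U^i_{L_1}$ for $i\le t$ and is bijective on the graded pieces of the unit groups of index $0\le i<t$. Moreover
\begin{equation}\label{trace}
\Tr(\fp_{L_2}^i)=\fp_{L_1}^{\lceil(i+(p-1)t)/p\rceil}.
\end{equation}
This gives (c), and (b) follows by passing through a tower of extensions of degree $p$. For (d), let $v_0$ generate $\fp_{L_2}^i$. By (b) there is $u\in L_2$ with $\Nm u\in\Tr(v_0)U^n_{L_1}$. By \eqref{trace}, $\Nm u-\Tr v_0$ lies in $\fp_{L_1}^{\lceil(i+t)/2\rceil+n}\subset\Tr(\fp_{L_2}^{i+n})$. So some $v\in v_0U^n_{L_2}$ has trace $\Nm u$.
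\end{proof}

\subsection{Brauer quotients}
If $P$ acts on a commutative ring $B$, its Brauer quotient is the $\FF_p$-algebra
\[B(P)=B^P\Big/\sum_{[P:P']=p}\Tr_{P'}^P(B^{P'}).\]
For $Z=\Spec B$ we write $\Br(Z)=\Spec B(P)$. The construction is functorial and commutes with inverting an element of $B^P$. If $P$ permutes a $\ZZ$-basis of $B$, the fixed basis elements give a basis of $B(P)$. For two such rings the natural map $B(P)\otimes B'(P)\to(B\otimes B')(P)$ is therefore an isomorphism.

\begin{lemma}\label{points}
If $Z$ is of finite type over $\ZZ$, the natural morphism $(Z_{\FF_p})^P\to\Br(Z)$ is bijective on $\bar\FF_p$-points.
\end{lemma}
\begin{proof}
The $\bar\FF_p$-points of $\Spec B^P$ are the $P$-orbits in $Z(\bar\FF_p)$. Traces vanish at a fixed point. If a point is not fixed, choose $P'$ of index $p$ containing its stabilizer. Its $P$-orbit splits into $p$ orbits of $P'$. These define $p$ distinct homomorphisms $B^{P'}\to\bar\FF_p$, whose sum is non-zero by linear independence of characters. So some trace does not vanish at the point.
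\end{proof}

\subsection{Root subgroups}\label{roots}
Let $\cV=(Y\otimes\QQ)^P=\Hom(X^P,\QQ)$. Call two roots equivalent if their restrictions to $\cV$ are positive multiples of each other, and let $\Sigma$ be the set of classes. For $a\in\Sigma$, let $U_a\subset G_0$ be the group generated by the root groups of the roots in $a$, and put
\[a_H=\sum_{\alpha\in a}\alpha\in X^P.\]
For $w\in W^P$, the Tits representative $n_w\in G_0(\ZZ)$ is fixed by $P$. Every class is $W^P$-conjugate to a simple class, that is, one containing a simple root. On a simple class we use the coordinates given by the pinning, and we carry them to the other classes by suitable $n_w$. There are two cases (see \cite[4.1]{BT2}).

\smallskip\noindent\textbf{Case I.} The class $a$ is a single $P$-orbit. The group $U_a$ is a vector group whose coordinates $u_\alpha$, $\alpha\in a$, are permuted by $P$. Put $\xi_a=\prod u_\alpha$.

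\smallskip\noindent\textbf{Case II.} Here $p=2$, and $a$ consists of a $P$-orbit $\mathfrak o$, divided into pairs $\{\alpha,\bar\alpha\}$, together with the sums $\alpha+\bar\alpha$. The group $U_a$ is a product of maximal unipotent subgroups of $\SL_3$, one for each pair. It has coordinates $u_\alpha,v_\alpha$ ($\alpha\in\mathfrak o$), permuted by $P$ and subject to $u_\alpha u_{\bar\alpha}=v_\alpha+v_{\bar\alpha}$. Put $\xi_a=\prod v_\alpha$.

\smallskip
In Case I all monomials, and in Case II those divisible by no $u_\alpha u_{\bar\alpha}$, form a $P$-stable basis of $\ZZ[U_a]$. The fixed ones are the powers of $\xi_a$. Thus in both cases
\begin{equation}\label{xi}
\ZZ[U_a](P)=\FF_p[\xi_a],\qquad\xi_a(tut^{-1})=a_H(t)\,\xi_a(u).
\end{equation}
We write $U_a(L)$ for the root group $U_a(\bE)^P$ of $G^*(L)=G_0(\bE)^P$. Let $L_2$ be the field of definition of $\alpha$ over $L$. In Case I, $U_a(L)=L_2$ and $\xi_a=\Nm_{L_2/L}u$. In Case II, let $L_1$ be the field of definition of $\alpha+\bar\alpha$. Then $U_a(L)=\{(u,v)\in L_2^2:\Tr_{L_2/L_1}v=\Nm_{L_2/L_1}u\}$ and $\xi_a=\Nm_{L_2/L}v$. By Lemma \ref{ram}(b) and (d),
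\begin{equation}\label{onto}
\text{every class in $L^\times/U^n_L$ contains a value of $\xi_a$ on $U_a(L)$.}
\end{equation}
The building of $G^*(L)$ embeds in that of $G_0(\bE)$, and $\cV$ is the set of rational points of one of its apartments. Since $2\omega(u)\ge\omega(v)$ in Case II, we have in both cases
\begin{equation}\label{fix}
u\in U_a(L)\text{ fixes }x\in\cV\iff\omega(\xi_a(u))+a_H(x)\ge0 .
\end{equation}

\section{The tame quasi-split group attached to $G$}

Let $\Omega=U^-T_0U^+$ be the big cell of $G_0$. It is the non-vanishing locus of the $P$-invariant function $d\in\ZZ[G_0]$ with $d(u^-tu^+)=\prod_{\alpha>0}\alpha(t)$, a matrix coefficient of an exterior power of the adjoint representation. As a scheme with $P$-action, $\Omega$ is the product of $T_0$ and the $U_a$. So $\ZZ[\Omega]$ has a $P$-stable basis, and
\begin{equation}\label{cell}
\ZZ[\Omega](P)=\FF_p[X^P]\otimes\FF_p[\xi_a:a\in\Sigma].
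\end{equation}

\begin{proposition}\label{brauer}
The scheme $\bar H=\Br(G_0)$ is a split connected reductive group over $\FF_p$. It has a maximal torus $\Br(T_0)$ with character group $X^P$. Its roots are the $a_H$, and its root groups are the $\Br(U_a)$, with additive coordinates $\xi_a$. Its dual group is $\hat G^P$.
\end{proposition}
\begin{proof}
A $P$-fixed element of $G_0(\bar\FF_p)$ lies in $B_0n_wB_0\subset n_w\Omega$ for some $w\in W^P$. By Lemma \ref{points}, $\bar H$ is therefore covered by the open subschemes $\Br(n_w\Omega)\cong\Br(\Omega)$. So it is smooth, by \eqref{cell}. The morphism $\Br(G_0\times G_0)\to\bar H\times\bar H$ is an isomorphism over each product of two such open sets, because $\ZZ[\Omega]$ has a $P$-stable basis. Hence it is an isomorphism, and likewise for three factors. By functoriality $\bar H$ is a group scheme, and $(G_{0,\FF_p})^P\to\bar H$ is a homomorphism.

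The torsion of $X_P$ is a $p$-group, so by \cite[Theorem 1.1]{ALRR} the reduced subgroup of $(G_{0,\FF_p})^P$ is connected and reductive. It maps onto $\bar H$, so $\bar H$ is connected and reductive too. The characters $a_H$ are non-zero and distinct. The assertions on the torus, roots and root groups now follow from \eqref{xi} and \eqref{cell}.

The image $\bar n_w\in\bar H(\FF_p)$ of $n_w$ normalizes $\Br(T_0)$ and acts on $X^P$ by $w$. Let $a$ be the class of a simple root $\alpha$. Let $w\in W^P$ be the product of the reflections in the roots of $a$ in Case I, and in the roots $\beta+\bar\beta$ of $a$ in Case II. In both cases $w\lambda=\lambda-\langle\lambda,\alpha^\vee\rangle a_H$ for $\lambda\in X^P$. So the coroot of $a_H$ is the image of $\alpha^\vee$ in $\Hom(X^P,\ZZ)=Y_P$. The group $\hat G^P$ has character lattice $Y_P$, with these images as simple roots and these $w$ as simple reflections \cite{ALRR}. The two based root data are thus dual.
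\end{proof}

The $\xi_a$ for simple $a$ give a pinning of $\bar H$. The Weil group acts on $\bar H$ preserving it, and wild inertia acts trivially. Let $H_0$ be the pinned $\ZZ$-group with $H_{0,\FF_p}=\bar H$. This action defines a quasi-split $F$-form $H^*$ of $H_0$, split over $L$, with maximal torus $T_H$ and $L$-group $\hat G^P\rtimes W_F$. The inclusion $X^P\subset X$ defines an $F$-homomorphism $\theta:T\to T_H$.

Choose root group parametrizations $y_a$ of $H_0$ over $\ZZ_p$ which reduce to the inverses of the $\xi_a$. Write $\bar n_w$ as the product of an element of $\Br(T_0)(\FF_p)$ and the Tits representative of $w$ for $H_0$. Taking the Teichm\"uller lift of the first factor gives a lift $n_w^H\in H_0(\ZZ_p)$ of $\bar n_w$. It normalizes $T_H$ and depends Galois-equivariantly on $w$.

\section{Congruences of stabilizers; wild descent}

\subsection{The norm homomorphism}
For $L_1=L$ or $\bE$, consider the graded subring $\sO_{L_1}$ of the group ring $L_1[z^{\QQ}]$, and the quotient $\sR$ of $\sO_L$, defined by
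\[\sO_{L_1}=\bigoplus_{c\in\QQ}(L_1)_{\ge c}\,z^{-c},\qquad\sR=\bigoplus_{c\in\QQ}(L_{\ge c}/L_{\ge c+r})\,z^{-c}.\]
Galois groups act trivially on $z$. Since $r\le s$, Lemma \ref{ram}(c) shows that the projection $\sO_{\bE}^P=\sO_L\to\sR$ factors through $\sO_{\bE}(P)$. In particular $\sR$ is an $\FF_p$-algebra.

A $P$-fixed point of $G_0(\sO_{\bE})$ is an equivariant ring homomorphism $\ZZ[G_0]\to\sO_{\bE}$. It induces $\ZZ[G_0](P)\to\sO_{\bE}(P)\to\sR$. By the definition of the group law on $\bar H$, this gives a group homomorphism
\[\cN:G_0(\sO_{\bE})^P\longrightarrow\bar H(\sR).\]
For $x\in Y\otimes\QQ$, let $z^x$ be the point of $T_0$ with $\chi(z^x)=z^{\chi(x)}$ for $\chi\in X$.

\begin{lemma}\label{graded}
Let $g\in G_0(\bE)$ and $x,y\in Y\otimes\QQ$. Then $gy=x$ if and only if $z^xgz^{-y}\in G_0(\sO_{\bE})$. The same holds for $H_0$ over $L$.
\end{lemma}
\begin{proof}
The ring $\ZZ[G_0]$ is the direct sum of the spaces $A_{\lambda,\mu}$ of functions with $f(tgt')=\lambda(t)\mu(t')f(g)$. For such $f$ we have $f(z^xgz^{-y})=f(g)z^{\lambda(x)-\mu(y)}$. This lies in $\sO_{\bE}$ exactly when it becomes integral on replacing the $z^c$ by compatible roots $\varpi^c$ of a uniformizer of $F$. So the condition says that $\varpi^xg\varpi^{-y}$ is an integral point of $G_0$ over a finite extension of $\bE$, that is, that it fixes the origin. Finally, $\varpi^{-y}$ carries the origin to $y$.
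\end{proof}

Let $y\in\cV$. For $g\in G^*(L)$ with $gy\in\cV$, and for $h\in H^*(L)$ with $hy\in\cV$, we define elements of $\bar H(\sR)$ by
\[\rho_y(g)=\cN(z^{gy}gz^{-y}),\qquad\rho_y(h)=\text{the reduction of }z^{hy}hz^{-y}.\]
On both groups $\rho_y(g'g)=\rho_{gy}(g')\rho_y(g)$. For $S\subset\cV$ we write
\[g\equiv_Sh\quad\text{if}\quad gy=hy\in\cV\ \text{ and }\ \rho_y(g)=\rho_y(h)\ \text{ for all }y\in S.\]
If $g\equiv_Sh$ and $g'\equiv_{gS}h'$, then $g'g\equiv_Sh'h$ and $g^{-1}\equiv_{gS}h^{-1}$. All these constructions are $W_F$-equivariant.

\subsection{The kernels}
For $x\in\cV$ let $K_x(L)=\{g\in G^*(L):gx=x,\ \rho_x(g)=1\}$. Put
\[K_{a,x}=\{u\in U_a(L):\omega(\xi_a(u))+a_H(x)\ge r\},\qquad K_T=\{t\in T(L):\theta(t)\in T_H(L)_r\}.\]

\begin{lemma}\label{kernel}
\begin{enumerate}
\item[(a)] The map $T(L)\to T_H(L)/T_H(L)_r$ is surjective, and $K_T=\Nm_{\bE/L}(Y\otimes U^n_{\bE})$.
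\item[(b)] For any positive system in $\Sigma$, and any ordering within each of the two products, multiplication is a bijection
\[\prod_{a<0}K_{a,x}\times K_T\times\prod_{a>0}K_{a,x}\longrightarrow K_x(L).\]
\item[(c)] The kernel of $\rho_x$ on the stabilizer of $x$ in $H^*(L)$ is $H^*(L)_{x,r}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The residue field of $L$ is algebraically closed. So $\bE^\times$, and with it $Y\otimes\bE^\times$, is a cohomologically trivial $P$-module \cite[IX, \S5 and X, \S7]{Ser}. Hence $T(L)=\Nm(Y\otimes\bE^\times)$. By \eqref{C}, $T_H(L)/T_H(L)_r=Y_P\otimes(L^\times/U_L^n)$, and $\theta\circ\Nm$ sends $y\otimes u$ to $\bar y\otimes\Nm u$. By Lemma \ref{ram}(b) this map is onto. Its kernel is generated by $Y\otimes U^n_{\bE}$ and the elements $(\gamma y-y)\otimes u$ with $\gamma\in P$. Such an element has the same norm as $y\otimes(\gamma^{-1}(u)/u)$, which lies in $Y\otimes U^n_{\bE}$ by Lemma \ref{ram}(a).

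(b) Conjugating by some $n_w$, we may take the standard positive system. If $g\in K_x(L)$, then $d(z^xgz^{-x})=d(g)$ lies in $1+L_{\ge r}$ and is a unit. So $z^xgz^{-x}\in\Omega(\sO_{\bE})$. Now let $g=\prod_{a<0}u_a\cdot t\cdot\prod_{a>0}u_a$ be any element whose factors fix $x$. The coordinates \eqref{cell} of $\rho_x(g)$ are the classes of $\xi_a(u_a)z^{a_H(x)}$ and of $\lambda(t)$, $\lambda\in X^P$. Together with \eqref{fix}, this gives (b). The same computation in the big cell of $H_0$ gives (c).
\end{proof}

\subsection{The congruence over $L$}
For a vector $\eta\in\cV$, let $M_\eta\subset G^*_L$ be the Levi subgroup generated by $T$ and the $U_a$ with $a_H(\eta)=0$. Let $U_\eta$ be generated by the $U_a$ with $a_H(\eta)>0$. Define $M^H_\eta$ and $U^H_\eta$ in $H^*_L$ in the same way. For $\eta=0$ the Levi subgroups are the whole groups.

\begin{proposition}\label{congL}
Let $S\subset\cV$ be finite and non-empty. For every $g\in M_\eta(L)$ with $gS\subset\cV$ there is $h\in M^H_\eta(L)$ with $g\equiv_Sh$. Conversely, for every $h\in M^H_\eta(L)$ with $hS\subset\cV$ there is such a $g$.
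\end{proposition}
\begin{proof}
By \cite[7.1.8, 7.4.4, 7.4.8]{BT1}, $g$ is the product of an element of the normalizer of $T$ in $M_\eta(L)$ and an element fixing $S$ pointwise. The latter is a product of elements of this normalizer and of root groups of $M_\eta$, each fixing $S$ pointwise. The same holds for $h$. So it suffices to treat such factors, in both directions.

The normalizers are generated by the tori and the elements $n_w$, respectively $n_w^H$. We have $n_w\equiv_\cV n_w^H$, and $t\equiv_\cV t'$ whenever $t'\in\theta(t)T_H(L)_r$. By Lemma \ref{kernel}(a), every $t'\in T_H(L)$ occurs in this way.

Next, let $u\in U_a(L)$ and $c\in\xi_a(u)U_L^n$. By \eqref{fix}, $u$ fixes $S$ if and only if $y_a(c)$ does, and then $u\equiv_Sy_a(c)$. By \eqref{onto}, every $c\in L$ occurs in this way.
\end{proof}

\section{Inner forms; tame and \'etale descent}

\subsection{Descent to $\bF$}\label{tame}
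The group $I=\Gal(L/\bF)$ has order prime to $p$. The set $\breve\cV=\cV^I$ consists of the rational points of an apartment for both $G^*(\bF)$ and $H^*(\bF)$. Let $S\subset\breve\cV$ be finite and non-empty, and let $\eta\in\breve\cV$. For $h\in M^H_\eta(\bF)$ with $hS\subset\breve\cV$, the elements $g$ given by Proposition \ref{congL} form an $I$-stable coset of
\[K_S^\eta(L)=M_\eta(L)\cap\bigcap_{y\in S}K_y(L).\]
By Lemma \ref{kernel} this group is open in the pro-unipotent radical of a parahoric subgroup of $M_\eta(L)$. So it is an inverse limit of nilpotent $I$-groups of $p$-power exponent, and $H^1(I,K_S^\eta(L))$ is trivial. The coset therefore has a fixed point. The same argument works with the two groups interchanged. Thus Proposition \ref{congL} holds over $\bF$.

Taking $S=\{x\}$, we see that the stabilizers of $x\in\breve\cV$ in $G^*(\bF)$ and $H^*(\bF)$ have the same image under $\rho_x$. On either side the kernel is open in the pro-unipotent radical of the parahoric subgroup, and the stabilizer modulo the parahoric subgroup is abelian. So the image is solvable exactly when the reductive quotient at $x$ is a torus, that is, when $x$ lies on no wall. Hence $G^*$ and $H^*$ have the same alcoves over $\bF$.

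\subsection{Inner forms}
Let $\sigma\in W_F$ be a Frobenius element and $C$ a $\sigma$-stable alcove in this apartment. By \cite[\S\S2.3--2.4]{DR} (see also \cite[\S5]{Gan19} and \cite[\S2.5]{Gan26}), we may identify $G(\bF)$ with $G^*(\bF)$ so that the Frobenius of $G$ is $\sigma_*=\Ad(\nu)\circ\sigma$. Here $\nu=tn_w$ stabilizes $C$, with $t\in T_{\rm ad}(\bF)$ and $w\in W^{I_F}$. Let $t_H$ be the $\bF$-point of the adjoint torus of $H^*$ with $a_H(t_H)=a_H(t)$ for all $a$, and put $\nu_H=t_Hn_w^H$.

The elements $\nu$ and $\nu_H$ act in the same way on $\breve\cV$. So $\nu_H$ stabilizes the alcove $C$ of $H^*$, and is therefore basic. We define $H$ to be the inner form of $H^*$ with $H(\bF)=H^*(\bF)$ and Frobenius $\Ad(\nu_H)\circ\sigma$ (see \cite{Kot}), which we also denote by $\sigma_*$. If $G$ is quasi-split we take $\nu=1$, so that $H=H^*$. Since $\sigma_*$ stabilizes an alcove,
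\[\cA=\breve\cV^{\sigma_*}\]
is the set of rational points of an apartment of $G(F)$, and also of one of $H(F)$ \cite[5.1.14]{BT2}. From now on $\eta$ denotes a vector in the translation space of $\cA$. Then $M_\eta U_\eta$ and $M_\eta^HU_\eta^H$ are parabolic $F$-subgroups of $G$ and $H$, and up to conjugacy all of them arise in this way.

\begin{lemma}\label{frob}
Let $g\in G(\bF)$, $h\in H(\bF)$ and $S\subset\breve\cV$. If $g\equiv_Sh$, then $\sigma_*g\equiv_{\sigma_*S}\sigma_*h$.
\end{lemma}
\begin{proof}
Congruences are preserved by $\sigma$, and by conjugation by the pair $n_w\equiv_\cV n_w^H$. It remains to treat the pair $t,t_H$. Put $\tau=tz^{-\omega(t)}$ and $\tau_H=t_Hz^{-\omega(t)}$; these are points of the adjoint tori over $\sO_{\bE}$ and $\sO_L$. Replacing $(g,y)$ by $(tgt^{-1},ty)$ conjugates $z^{gy}gz^{-y}$ by $\tau$, and similarly for $h$. So we need $\cN\circ\Ad(\tau)=\Ad(\tau_H)\circ\cN$.

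The ring $\FF_p[\bar H]$ is spanned by classes of invariant functions $f\in A_{\lambda,\mu}$ with $\lambda,\mu\in X^P$. Conjugation by $\tau$ multiplies $f$ by $(\lambda-\mu)(\tau)$. If the class of $f$ is non-zero, then $\lambda-\mu$ lies in the root lattice of $\bar H$, and this factor equals $(\lambda-\mu)(\tau_H)$.
\end{proof}

\subsection{Descent to $F$}
For $x\in\cA$ put $K_x=G(F)\cap K_x(L)$ and $K^H_x=H(F)\cap H^*(L)_{x,r}=H(F)_{x,r}$.

\begin{theorem}\label{congF}
\begin{enumerate}
\item[(a)] Let $S\subset\cA$ be finite and non-empty. For every $g\in M_\eta(F)$ with $gS\subset\cA$ there is $h\in M^H_\eta(F)$ with $g\equiv_Sh$, and conversely. In particular $\rho_x$ induces an isomorphism $G(F)_x/K_x\cong H(F)_x/H(F)_{x,r}$.
\item[(b)] $G(F)_{x,r}\subset K_x\subset G(F)_{x,r/(2|P|)}$. If $gx\in\cA$, then $gK_xg^{-1}=K_{gx}$.
\item[(c)] $K_x=(K_x\cap U_{-\eta})(K_x\cap M_\eta)(K_x\cap U_\eta)$. As $x$ moves to infinity in the direction $\eta$, the first factor decreases to $1$, the second is constant, and the third increases to $U_\eta(F)$.
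\item[(d)] $K_x$ fixes every $y\in\cA$ with $|a_H(y-x)|\le r$ for all $a$.
\end{enumerate}
Assertions (c) and (d) also hold for the groups $K_x^H$.
\end{theorem}
\begin{proof}
Given $h$, the elements $g\in M_\eta(\bF)$ with $g\equiv_Sh$ form a coset of $K_S^\eta(L)^I$ by Section \ref{tame}. It is $\sigma_*$-stable by Lemma \ref{frob}. Regard parahoric subgroups over $L$ and $\bF$ as perfect pro-algebraic groups over $\bar\FF_p$. By Lemma \ref{kernel}, $K_S^\eta(L)$ is a product of Bruhat--Tits filtration subgroups of root groups and of a quotient of $Y\otimes U_{\bE}^n$. So it is connected and pro-unipotent. Since $|I|$ is prime to $p$, the same is true of its $I$-fixed subgroup. By Lang's theorem the coset has a $\sigma_*$-fixed point. The other direction is proved in the same way, and (a) follows.

In terms of the valuation $\phi_a$ of the root datum, $\omega(\xi_a(u))+a_H(x)$ equals $\phi_a(u)+\alpha(x)$ multiplied by $|a|$ in Case I, and by $2|\mathfrak o|$ in Case II. Also $T(L)_r\subset K_T\subset T(L)_{r/|P|}$ by Lemma \ref{kernel}(a). This gives the inclusions in (b), and the rest of (b) follows from the product rule for $\rho$. Assertion (c) follows from Lemma \ref{kernel}(b) by taking fixed points, since the decomposition is unique. Assertion (d) follows from the same lemma and \eqref{fix}.
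\end{proof}

\begin{remark}\label{sharp}
Let $F$ be a $p$-adic field containing the $p$-th roots of unity, let $E=F(\varpi^{1/p})$, and let $G=\Res_{E/F}\SL_2$. Then $j=p\,\omega(p)/(p-1)$ and $s=\omega(p)$. On root groups the congruence is given by $\Nm:\fO_E\to\fO_F/F_{\ge r}$. This map is not additive for any $r>s$, because $\Nm(p)=p^p$. So the constant $1-1/p$ is optimal for this congruence.
\end{remark}

\section{Congruences of Hecke algebras}

Let $\epsilon_x$ be the Haar probability measure on $K_x$, and write $[g]_{x,y}=\epsilon_x*\delta_g*\epsilon_y$ for $g\in G(F)$. Let $\cH_{x,y}$ be the $\ZZ[1/p]$-span of these measures. It has a basis indexed by $K_x\backslash G(F)/K_y$. The groups $K_x$ are pro-$p$, so convolution maps $\cH_{x,y}\times\cH_{y,y'}$ to $\cH_{x,y'}$. In particular $\cH_{x,x}=\cH(G(F),K_x)$. Define $\cH^H_{x,y}$ in the same way.

The points $x$ and $gy$ lie in a common apartment. So every $g$ can be written as $g=g_1g_2$ with $x_1=g_1^{-1}x$ and $y_1=g_2y$ in $\cA$. By Theorem \ref{congF}(a) there are $h_1,h_2\in H(F)$ with $g_1\equiv_{x_1}h_1$ and $g_2\equiv_yh_2$. We set
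\begin{equation}\label{Phi}
\Phi\,[g_1g_2]_{x,y}=[h_1h_2]_{x,y}.
\end{equation}

\begin{theorem}\label{hecke}
Formula \eqref{Phi} defines a bijection $K_x\backslash G(F)/K_y\to K_x^H\backslash H(F)/K_y^H$ for all $x,y\in\cA$. The linear extensions $\Phi:\cH_{x,y}\to\cH^H_{x,y}$ commute with convolution and with inversion. In particular
\[\cH(G(F),K_x)\cong\cH(H(F),H(F)_{x,r})\]
as $\ZZ[1/p]$-algebras. The Haar measures can be normalized so that all corresponding double cosets have equal volumes.
\end{theorem}
\begin{proof}
\emph{The map is well defined.} Let $g_1'g_2'$ be a second such product in the same double coset, with associated $x_1',y_1',h_1',h_2'$. Multiplying $g_1$ on the left by an element of $K_x$, or $g_2$ on the right by an element of $K_y$, does not affect the congruences. So we may assume $g_1g_2=g_1'g_2'$. Then $g_0=g_1'^{-1}g_1=g_2'g_2^{-1}$ carries $x_1$ to $x_1'$ and $y_1$ to $y_1'$. By Theorem \ref{congF}(a) there is one element $h_0$ congruent to $g_0$ at both $x_1$ and $y_1$. We get $g_1\equiv_{x_1}h_1'h_0$ and $g_2\equiv_yh_0^{-1}h_2'$. Hence $h_1'h_0\in K_x^Hh_1$ and $h_0^{-1}h_2'\in h_2K_y^H$, so that $h_1'h_2'\in K_x^Hh_1h_2K_y^H$.

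The construction is symmetric in $G$ and $H$, so it gives a bijection. It clearly commutes with inversion.

\emph{Reduction to short segments.} Call $f'\in\cH_{y,y'}$ \emph{good} if $\Phi(f*f')=\Phi(f)*\Phi(f')$ for all $x$ and all $f\in\cH_{x,y}$. Linear combinations and products of good elements are good. If $gy'=y$, then $[g']_{x,y}*[g]_{y,y'}=[g'g]_{x,y'}$, and \eqref{Phi} shows that $[g]_{y,y'}$ is good. Since
\[[g_1g_2]_{x,y}=[g_1]_{x,x_1}*[1]_{x_1,y_1}*[g_2]_{y_1,y},\]
it suffices to prove that each $[1]_{y,y'}=\epsilon_y*\epsilon_{y'}$ is good.

If $y''$ lies on the segment $[y,y']$, Theorem \ref{congF}(c) with $\eta=y'-y$ gives $K_{y''}\subset K_yK_{y'}$. So $[1]_{y,y'}=[1]_{y,y''}*[1]_{y'',y'}$; for the usual filtrations this convexity goes back to \cite{SS}. After subdividing the segment, we may assume that $y$ and $y'$ lie in a common closed alcove of $G(F)$. By Theorem \ref{congF}(d) we may also assume that $K_y$ and $K_y^H$ fix $y'$.

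\emph{Short segments.} Let $f=[g]_{x,y}$. Some apartment contains this alcove and the point $g^{-1}x$. So we can write $g=g_1g_2$ with all three points $x_1=g_1^{-1}x$, $g_2y$ and $g_2y'$ in $\cA$. Choose $h_1,h_2$ with $g_1\equiv_{x_1}h_1$ and $g_2\equiv_{\{y,y'\}}h_2$. Then, with probability measures,
\[f*[1]_{y,y'}=\int_{K_y}[g_1\cdot g_2k]_{x,y'}\,dk,\qquad\Phi(f)*[1]_{y,y'}=\int_{K^H_y}[h_1\cdot h_2k']_{x,y'}\,dk'.\]
By Theorem \ref{congF}(a) for $S=\{y,y'\}$, the groups $K_y$ and $K_y^H$ have the same image under $\rho_{y'}$. Each integral is an average over this finite group. If $\rho_{y'}(k)=\rho_{y'}(k')$, then $g_2k\equiv_{y'}h_2k'$, so $\Phi$ carries the first integrand to the second. Thus $[1]_{y,y'}$ is good.

\emph{Volumes.} The coefficient of $\epsilon_y$ in $[g^{-1}]_{y,x}*[g]_{x,y}$ is $\vol(K_y)/\vol(K_xgK_y)$. So $\Phi$ preserves this ratio and, by inversion, the ratio $\vol(K_x)/\vol(K_xgK_y)$. It is therefore enough to arrange $\vol(K_x)=\vol(K_x^H)$ for a single $x$.
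\end{proof}

The same proof applies to the pair $M_\eta,M_\eta^H$, with the subgroups $K_x\cap M_\eta$ and $K_x^H\cap M^H_\eta$. Note also that a congruence of level $r$ implies one of any level $r_1\le r$. So the isomorphism of level $r$ restricts to that of level $r_1$.

\section{Transfer of representations}

Let $\Rep_r(G)$ be the category of smooth complex representations of $G(F)$ that are generated by their $K_x$-fixed vectors, $x\in\cA$. Define $\Rep_r(H)$, and the categories for Levi subgroups, in the same way. Then $\Rep_r(H)$ is the category of representations of depth less than $r$ \cite{MP}. By Theorem \ref{congF}(b), $\Rep_r(G)$ contains all representations of depth less than $r/(2|P|)$, and only representations of depth less than $r$. For small $r$, both are the depth-zero categories.

\begin{theorem}\label{reps}
\begin{enumerate}
\item[(a)] The category $\Rep_r(G)$ is a product of Bernstein blocks. There is an equivalence $\cT:\Rep_r(H)\to\Rep_r(G)$ with isomorphisms $(\cT\pi)^{K_x}\cong\pi^{K_x^H}$ that are compatible with $\Phi$.
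\item[(b)] The functors $\cT$ for $G$ and its Levi subgroups commute with normalized parabolic induction and Jacquet functors. They commute with twisting by $|\chi|^c$, for $\chi$ an $F$-rational character and $c\in\CC$.
\item[(c)] An irreducible $\pi$ is supercuspidal, square-integrable modulo the centre, tempered, or the Steinberg representation if and only if $\cT\pi$ is. If $G$ is semisimple, $\cT$ preserves formal degrees for the measures of Theorem \ref{hecke}.
\end{enumerate}
\end{theorem}
\begin{proof}
Write $M=M_\eta$, $U=U_\eta$ and $x_i=x+i\eta$, and let $V$ be a smooth representation of $G(F)$. By Theorem \ref{congF}(c), for $i'\ge i$ the idempotent $\epsilon_{x_{i'}}$ acts on $V^{K_{x_i}}$ by averaging over $K_{x_{i'}}\cap U$. With these transition maps, projection to the Jacquet module gives a map
\begin{equation}\label{jac}
\varinjlim_iV^{K_{x_i}}\longrightarrow(V_U)^{K_x\cap M}.
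\end{equation}
It is injective because the groups $K_{x_i}\cap U$ exhaust $U(F)$. It is surjective because a $(K_x\cap M)$-fixed vector of $V$ is fixed by $K_{x_i}\cap U_{-\eta}$ for large $i$, and then applying $\epsilon_{x_i}$ does not change its class in $V_U$.

(a) Let $V$ be irreducible, and embed it in the representation induced from an irreducible supercuspidal representation $\tau$ of $M(F)$. If $\tau^{K_x\cap M}\ne0$, then $V\in\Rep_r(G)$ by \eqref{jac}. Conversely, let $f\neq0$ be a $K_x$-fixed function in the induced space. The building is the union of the $M(F)U(F)$-translates of our apartment, so $f(g)\neq0$ for some $g$ with $gx\in\cA$. The vector $f(g)$ is fixed by $K_{gx}\cap M$.

So $V\in\Rep_r(G)$ if and only if $\tau\in\Rep_r(M)$. The latter condition is stable under unramified twists and under the normalizer of the maximal split torus of $\cA$. Hence it depends only on the inertial class of $(M,\tau)$, and $\Rep_r(G)$ is a product of blocks by \cite{BD}. The representations compactly induced from the trivial characters of the $K_x$ form a family of finitely generated projective generators of it. So $V\mapsto(V^{K_x})_x$ is an equivalence onto the category of modules over the system $(\cH_{x,y}\otimes\CC)$. The same holds for $H$ and for Levi subgroups, and (a) follows from Theorem \ref{hecke}.

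(b) Let $m\in M(F)$. Under \eqref{jac}, the element $[m]_{x,y}$ for $M$ acts on the class of $v\in V^{K_{y_i}}$ as the element $[m]_{x_{i'},y_i}$ for $G$ does, for all large $i'$. The element $z^\eta$ centralizes $M$, so $\rho_{y+i\eta}=\rho_y$ on $M$, and similarly on $M^H$. Hence if $m$ and $m^H$ correspond under \eqref{Phi} for $M$, then $\Phi[m]_{x_{i'},y_i}=[m^H]_{x_{i'},y_i}$. So $\cT$ commutes with unnormalized Jacquet functors. By the description of the blocks in (a), parabolic induction preserves the categories $\Rep_r$. It is the right adjoint of the Jacquet functor, so $\cT$ commutes with it as well.

The groups $M$ and $M^H$ have the same $F$-rational characters $\chi$, viewed as elements of $X^P$. If $my\in\cA$, then $\omega(\chi(m))=\chi(y-my)$. So $|\chi|$ takes the same value on corresponding double cosets, which gives the assertion on twists. On both sides the modulus character is $|\chi|$ with $\chi=\sum_{a_H(\eta)>0}a_H$. So the normalized functors correspond too.

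(c) The $K_x^H$-bi-invariant matrix coefficients of $\pi$ and the $K_x$-bi-invariant ones of $\cT\pi$ are the same functions on the set of double cosets. The bijection of double cosets preserves volumes. It also matches the subgroups $G(F)^1$ and $H(F)^1$ on which all $|\chi|$ are trivial. The map $\theta$ restricts to an isogeny between the split centres, and a central element $t$ is congruent to $\theta(t)$. So the central character of $\pi$ is unitary if and only if that of $\cT\pi$ is.

Supercuspidality means that the coefficients have compact support on $G(F)^1$. Given a unitary central character, square-integrability and temperedness mean that they are $L^2$, respectively $L^{2+\varepsilon}$ for all $\varepsilon>0$, on $G(F)^1$. So all three properties transfer. Since $\Phi$ commutes with inversion, the invariant inner products on the fixed spaces agree up to a scalar, and Schur orthogonality gives the equality of formal degrees. Finally, the trivial representation is the module on which every $[g]_{x,y}$ acts by $1$, so it is preserved. The Steinberg representation is the only square-integrable constituent of the unnormalized induction of the trivial character of a minimal parabolic subgroup, so it is preserved too.
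\end{proof}

\section{Comparison with Langlands functoriality}\label{params}

In this section $r=s$. For $G$ quasi-split, the functor $\cT$ for the Levi subgroup $T$ is pull-back along $\theta$, which is dual to $\hat T^P\subset\hat T$. So by Theorem \ref{reps}(b), principal series representations are transferred as $\iota$ predicts. We now consider other representations.

\subsection{Formal degrees}
Let $G$ be semisimple. For a discrete parameter $\varphi$, let $S_\varphi$ be its centralizer in the dual group, and let $\varphi_0$ be the parameter of the Steinberg representation. The formal degree conjecture \cite{HII}, normalized as in \cite{GR}, asserts that the representation $\pi$ with enhanced parameter $(\varphi,\varrho)$ satisfies
\begin{equation}\label{HII}
\frac{\deg\pi}{\deg\mathrm{St}}=\dim\varrho\cdot\frac{|S_{\varphi_0}|}{|S_\varphi|}\cdot\left|\frac{\gamma(0,\Ad\circ\varphi,\psi)}{\gamma(0,\Ad\circ\varphi_0,\psi)}\right|.
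\end{equation}

\begin{proposition}
Let $\varphi$ be a discrete parameter of $H$ with $\varphi(\gamma)=1\rtimes\gamma$ for $\gamma\in I_F^j$. Then $S_{\iota\circ\varphi}=S_\varphi$. If $\pi\in\Rep_s(H)$ is square-integrable, then \eqref{HII} holds for $(\pi,\varphi)$ if and only if it holds for $(\cT\pi,\iota\circ\varphi)$ with the same value of $\dim\varrho$.
\end{proposition}
\begin{proof}
An element of $\hat G$ centralizing $\iota\circ\varphi(I_F^j)$ lies in $\hat G^P=\hat H$. This proves the first claim. The principal $\SL_2$ of the pinned group $\hat G$ lies in $\hat H$. It is principal there, since the positive $a_H$ have the same sum as the positive roots of $G$. So $\iota$ matches the parameters $\varphi_0$.

Write $\hat{\mathfrak g}=\hat{\mathfrak h}\oplus\mathfrak m$ with $\mathfrak m^P=0$. By Theorem \ref{reps}(c) it remains to see that $|\gamma(0,\mathfrak m\circ\varphi,\psi)|$ does not depend on $\varphi$. For $0\le u\le j$ the group $I_F^u$ has no invariants in $\mathfrak m$, and for $u\ge j$ its action does not depend on $\varphi$. So the $L$-factors are trivial and the Artin conductor does not depend on $\varphi$. Since $\varphi$ is bounded, the conductor determines the absolute value of the $\epsilon$-factor.
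\end{proof}

\subsection{Base change}
Let $E/F$ be totally ramified and cyclic of degree $p$, and let $G=\Res_{E/F}\GL_k$. The map $f\mapsto f\otimes\dots\otimes f$ is an isomorphism $\FF_p[\GL_k]\to\ZZ[G_0](P)$ of Hopf algebras which respects the pinnings. So $H=\GL_k$, and on $\GL_k(\fO_E)$ the map $\rho_0$ applies the norm to each matrix entry. We write $\varphi_\pi$ for the Langlands parameter of $\pi$.

\begin{proposition}\label{BC}
Given $k$ and $m$, there is $j_0$, independent of the fields, with the following property. Suppose that $j\ge j_0$, and let $\pi$ be an irreducible representation of $\GL_k(F)$ with a non-zero vector fixed by the $m$-th principal congruence subgroup. Then $\varphi_{\cT\pi}$ is the restriction of $\varphi_\pi$ to $W_E\times\SL_2(\CC)$.
\end{proposition}
\begin{proof}
By \cite[Theorem 1.3]{ABPS} there is $l\ge m$, depending only on $k$ and $m$, such that for $l$-close fields the local Langlands correspondence for $\GL_k$ turns Kazhdan's transfer at level $m$ into Deligne's transfer of parameters. Take $j_0=3l$, so that $l\le s$. Then the norm identifies Deligne's triples $(\fO/\fp^l,\fp/\fp^{l+1},\fp/\fp^{l+1}\to\fO/\fp^l)$ for $E$ and $F$. For a cocharacter $\lambda$ and $k_1,k_2\in\GL_k(\fO_E)$, formula \eqref{Phi} at level $m$ sends the double coset of $k_1\lambda(\varpi_E)k_2$ to that of $\rho_0(k_1)\lambda(\Nm\varpi_E)\rho_0(k_2)$. So $\Phi$ is Kazhdan's map for this identification.

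It remains to show that the associated Deligne isomorphism is induced by the inclusion $W_E\subset W_F$. Let $F_1/F$ be finite Galois with $\Gal(F_1/F)^l=1$ and ramification index $e_1$. Deligne's equivalence \cite{Del} attaches to $F_1$ its triple of length $e_1l$, viewed as an extension of the triple of $F$. The extension $E_1=EF_1$ of $F_1$ is totally ramified and cyclic of degree $p$. Its break is $\psi_{F_1/F}(j)\ge e_1(j-l)\ge2e_1l$, where $\psi_{F_1/F}$ is the Herbrand function. So $\Nm_{E_1/F_1}$ identifies the triples of length $e_1l$ of $E_1$ and $F_1$. It extends $\Nm_{E/F}$ and commutes with $\Gal(E_1/E)=\Gal(F_1/F)$. Moreover $\Gal(E_1/E)^l=1$, because $I_E^l\subset I_F^l$ for $l\le j$. Thus Deligne's equivalence is $F_1\mapsto EF_1$, as required.
\end{proof}

\subsection{From $\SO_{2N+1}$ to $\mathrm U_{2N}$}
Let $F$ be a finite extension of $\QQ_2$, let $E/F$ be ramified quadratic, and let $G=\mathrm U_{2N}$ be quasi-split. The lattice $X^P$ has the basis $\chi_i=e_i-e_{2N+1-i}$, $1\le i\le N$. The $a_H$ are the $\pm\chi_i\pm\chi_{i'}$ ($i\ne i'$) and the $\pm\chi_i$, so $H$ is the split group $\SO_{2N+1}$. A parameter of $G$ is determined by the associated $2N$-dimensional representation of $W_E\times\SL_2(\CC)$ \cite[Theorem 8.1]{GGP}. In these terms $\iota$ is restriction from $W_F$ to $W_E$.

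We use the following properties of the correspondences of \cite{Art,Mok} (see also \cite{Moe}). For unitary groups, ``symplectic'' and ``dual'' mean conjugate-symplectic and conjugate-dual, and the general linear groups are taken over $E$.
\begin{enumerate}
\item[(L1)] If $\pi$ is square-integrable, $\varphi_\pi$ is a sum of distinct irreducible symplectic representations.
\item[(L2)] If moreover $\delta$ is a unitary discrete series representation of a general linear group, then the induced representation $\delta\rtimes\pi$ is reducible exactly when $\varphi_\delta$ is symplectic and does not occur in $\varphi_\pi$.
\item[(L3)] Suppose $\pi$ is the Langlands quotient of $\delta_1|\det|^{c_1}\times\dots\times\delta_a|\det|^{c_a}\rtimes\tau$, where $\tau\subset\delta_{a+1}\times\dots\times\delta_b\rtimes\pi_0$ and the $\delta_i$ and $\pi_0$ are unitary discrete series. Put $c_i=0$ for $i>a$. Then $\varphi_\pi$ is the sum of $\varphi_{\pi_0}$, the $\varphi_{\delta_i}|\cdot|^{c_i}$, and the duals of the latter.
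\end{enumerate}

\begin{theorem}
Given $N$ and $m$, there is $j_0$, independent of the fields, with the following property. Suppose that $j\ge j_0$, and let $\pi$ be an irreducible representation of $\SO_{2N+1}(F)$ of depth less than $j/2$ whose parameter is trivial on $I_F^m$. Then the representation $\cT\pi$ of $\mathrm U_{2N}(F)$ has parameter $\iota\circ\varphi_\pi$.
\end{theorem}
\begin{proof}
A representation of $\GL_k(F)$ whose parameter is trivial on $I_F^m$ has depth at most $m$ (see \cite[Proposition 1.4]{ABPS}). So it has a non-zero vector fixed by the principal congruence subgroup of level $m+2$. Choose $j_0\ge m$ such that Proposition \ref{BC} applies at this level for all $k\le2N(2N+2)$. Since $W_EI_F^m=W_F$, distinct irreducible representations trivial on $I_F^m$ remain distinct and irreducible on $W_E$.

The Levi subgroup $\Res_{E/F}\GL_k\times\mathrm U_{2N}$ of $\mathrm U_{2N+2k}$ corresponds to $\GL_k\times\SO_{2N+1}$. By functoriality of $\Br$, the functor $\cT$ for it is the product of the functors for the two factors. The number $s=j/2$ does not depend on the rank. So Theorem \ref{reps}(b) gives $\cT(\delta\rtimes\pi)=\cT\delta\rtimes\cT\pi$.

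Suppose first that $\pi$ is square-integrable, so that $\cT\pi$ is too. Let $\vartheta\boxtimes S_a$ be a summand of $\varphi_\pi$, where $S_a$ is the irreducible representation of $\SL_2(\CC)$ of dimension $a$. Choose $b\equiv a\pmod2$ with $2N<b\le2N+2$. For $c=a,b$ let $\delta_c$ be the discrete series representation with parameter $\vartheta\boxtimes S_c$. By Proposition \ref{BC}, $\cT\delta_c$ has parameter $\vartheta|_{W_E}\boxtimes S_c$.

By (L1) and (L2), $\delta_b\rtimes\pi$ is reducible. So $\cT\delta_b\rtimes\cT\pi$ is reducible, and $\vartheta|_{W_E}\boxtimes S_b$ is conjugate-symplectic. Hence so is $\vartheta|_{W_E}\boxtimes S_a$. On the other hand $\delta_a\rtimes\pi$ is irreducible, and therefore $\cT\delta_a\rtimes\cT\pi$ is irreducible. By (L2), $\vartheta|_{W_E}\boxtimes S_a$ occurs in $\varphi_{\cT\pi}$. These summands are distinct and their dimensions add up to $2N$. So they exhaust $\varphi_{\cT\pi}$.

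In general write $\pi$ as in (L3). The $\delta_i$ and $\pi_0$ have depth less than $j/2$, and their parameters are trivial on $I_F^m$. By Theorem \ref{reps}, $\cT\pi$ is obtained in the same way from the $\cT\delta_i$, the same exponents $c_i$, and $\cT\pi_0$. The theorem now follows from (L3), Proposition \ref{BC} and the square-integrable case.
\end{proof}

\end{document}
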